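\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\SR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Positivstellens\"atze with linearly many squares]{Positivstellens\"atze without denominator\\ with linearly many squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Schm\"udgen's theorem, a polynomial function which is positive on a compact real algebraic variety is a sum of squares of polynomial functions. We prove that $250n$ squares suffice on every such variety of dimension $n\geq 1$. The linear order of growth is optimal. The same bound follows for the theorems of Reznick and Putinar. We also show that a non-negative regulous function on $\R^n$ is a sum of $16n$ squares of regulous functions, which can be chosen locally Lipschitz when the given function is a polynomial.
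\end{abstract}

\maketitle

\section{Introduction}

Two questions come with any representation of a positive function as a sum of squares: whether denominators can be avoided, and how many squares are needed. For the first one, Fichou, Monnier and Quarez \cite{FMQ} obtained Positivstellens\"atze without denominator in several rings of regulous (that is, continuous rational) functions. For polynomial functions the fundamental result is due to Schm\"udgen \cite{Sc}: if a finitely generated $\R$-algebra $A$ has a compact set of real points, then every element of $A$ which is positive at these points is a sum of squares in $A$. The theorems of Reznick \cite{Re} and Putinar \cite{Pu} are closely related to it. The proofs of these results give no bound on the number of squares that is independent of the function.

The second question is usually studied with denominators allowed. Pfister \cite{Pf2} proved that $2^n$ squares suffice in $\R(x_1,\ldots,x_n)$, whereas $n+2$ squares are sometimes necessary for $n\geq2$ as a consequence of \cite{CEP} (see \cite{Be}). Bounds exponential in the dimension were then obtained by Mah\'e \cite{Ma} for positive regular functions and for $-1$ in an algebra without real points, and by Banecki and Kowalczyk \cite{BK} for regulous functions.

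\vskip 5mm

In this paper we treat both questions at once. Our main result (Theorem \ref{main}) is the following quantitative form of Schm\"udgen's theorem.

\begin{quote}
{\it Let $A$ be a finitely generated $\R$-algebra of dimension $n\geq1$ whose set of real points is compact. Every element of $A$ which is positive on this set is a sum of $250n$ squares in $A$.}
\end{quote}

\noindent The algebra may be singular or non-reduced, and the bound depends neither on its embedding dimension nor on the degree or the minimum of the function. We know of no published bound of this kind in arbitrary dimension. The statement cannot be extended to all sums of squares, since the Pythagoras number of a real affine algebra of dimension at least three is infinite \cite{CDLR}. It is also optimal up to the constant, since $n+1$ squares may be necessary \cite{DLP}. We have not tried to optimize this constant, and we do not determine its best value.

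As consequences, we get a linear number of squares in Reznick's theorem on uniform denominators and in Putinar's theorem (Corollaries \ref{reznick} and \ref{putinar}). The method also replaces the bound $2^n$ of \cite{BK} by $16n$ in the regulous Positivstellensatz of \cite{FMQ}, and gives the same bound in its Lipschitz version due to Banecki \cite{Ba} (Theorem \ref{regulous}).

\vskip 5mm

The proof has three steps. In Section \ref{sec-reg} we work on a torus and allow denominators without real zeros. The spectral factor of a positive polynomial in one variable does not depend rationally on parameters, but an explicit norm identity provides a substitute which costs only two squares for each variable. In Section \ref{sec-trig} we remove the denominators, one variable at a time, without increasing the number of squares. The point is that a sum of squares becomes a split quadratic form along the polar divisor, so that we can argue in the spirit of the strong approximation theorem of Eichler and Kneser \cite{Kn}. In Section \ref{sec-unif} we map an arbitrary compact variety to a torus. This introduces one denominator, which is the same for all functions. It is eliminated in Section \ref{sec-pss} by an identity modelled on W\"ormann's proof of Schm\"udgen's theorem \cite{BW}.

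\section{Positive regular functions on tori}\label{sec-reg}

\subsection{Notation}

Rings are commutative $\R$-algebras, and ``positive'' always means strictly positive. We denote by $\Sigma_m(A)$, or $\Sigma_m$, the set of sums of $m$ squares in $A$. We write $A[i]=A\otimes_\R\C$, and $a\mapsto\bar a$ for the conjugation of $A[i]$ over $A$. The standard bilinear form on $A^m$ is $\langle x,y\rangle$, and $|x|^2=\langle x,x\rangle$. A vector is \emph{unimodular} if its coordinates generate the unit ideal.

We shall use that $\Sigma_2\cdot\Sigma_{2m}\subset\Sigma_{2m}$, and that a non-negative polynomial in one variable is a sum of two squares. Applied to $(1+T)^{2k}-1-2kT$, the latter fact gives
\begin{equation}\label{bernoulli}
s\in\Sigma_m\ \Longrightarrow\ (1+s)^{2k}-1\in\Sigma_{m+2}.
\end{equation}

For a real algebraic set $B$, we denote by $\OO(B)$ the ring of regular functions on $B$, namely quotients of polynomial functions whose denominator has no zero on $B$ \cite{BCR}. If $B$ is compact, $\OO(B)$ is dense in the ring of continuous functions on $B$.

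Let $\T\subset\R^2$ be the unit circle, and let $\R[\T^N]$ be the ring of polynomial functions on $\T^N$. Thus $\R[\T^N][i]=\C[\zeta_1^{\pm1},\ldots,\zeta_N^{\pm1}]$ with $\bar\zeta_j=\zeta_j^{-1}$.

\subsection{Positive polynomials depending on parameters}

In this subsection, $B$ is a compact real algebraic set and $R=\OO(B)$. The following lemma can be seen as an explicit instance of the norm principles for quadratic forms (see \cite[Ch. VII]{La}), applied to the algebra of factorizations of a polynomial.

\begin{lem}\label{norm}
Let $P\in R[t]$ be monic of degree $2k\geq2$ and positive on $B\times\R$. There exist a positive $\sigma\in R$ and $g\in R[i][t]$ such that $g\bar g\equiv-\sigma \pmod P$.
\end{lem}

\begin{proof}
We start with a universal identity. Let $z_1,\ldots,z_{2k},Y$ be indeterminates and let $p=(p_1,\ldots,p_{2k})$ be the coefficients of $\prod_j(t-z_j)$. For $S\subset\{1,\ldots,2k\}$ of cardinality $k$, set
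$$\eta_S=\frac1{2i}\Big(\sum_{j\in S}z_j-\sum_{j\notin S}z_j\Big),\qquad \chi(Y)=\prod_S(Y-\eta_S).$$
The product $\prod_{S\ni1}(Y-\eta_S)$ is symmetric in $z_2,\ldots,z_{2k}$, so it equals $G(Y,z_1)$ for some $G\in\C[p][Y,t]$. Conjugation of the coefficients sends $\eta_S$ to $-\eta_S$, which is the element attached to the complement of $S$. Hence $\chi\in\R[p][Y]$ and $G\bar G-\chi$ vanishes at $t=z_1$. By symmetry it vanishes at every $z_j$, so it is divisible by $\prod_j(t-z_j)$ in $\R[p][Y,t]$.

We now substitute the coefficients of $P$ for $p$. For any $c\in R$ we get
$$G(c,t)\,\bar G(c,t)\equiv\chi(c)\pmod P,$$
and it remains to choose $c$ such that $\chi(c)<0$ on $B$.

At a point of $B$, the roots $z_j$ of $P$ form $k$ pairs of conjugate non-real numbers, and $\re\eta_S=\sum_{j\in S}\im z_j$. This number is maximal for exactly one subset $S$, which indexes the roots in the upper half-plane. Let $\mu_1>\mu_2$ be the largest and the second largest of the numbers $\re\eta_S$. They are continuous functions on $B$, so there is $c\in R$ with $\mu_2<c<\mu_1$. At every point of $B$, the real monic polynomial $\chi$ has one simple root with real part greater than $c$, and all its other roots have real part smaller than $c$. The first root is then real, and $\chi(c)<0$.
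\end{proof}

\begin{ex}
For $P=t^2+p$, the numbers $\eta_S$ are $\pm\sqrt p$. One may take any $c$ with $c^2<p$, and the proof gives $g=c+it$ and $\sigma=p-c^2$.
\end{ex}

\begin{prop}\label{step}
Let $f\in R\otimes_\R\R[\T]$ be positive on $B\times\T$. There exist a positive $\sigma\in R$ and $a,b\in R[i][\zeta]$ such that
$$f=a\bar a+\sigma\, b\bar b.$$
\end{prop}

\begin{proof}
Write $f=\sum_{|l|\leq k}f_l\zeta^l$ with $k\geq1$ and put $\zeta=(t+i)/(t-i)$. Then $P=(t^2+1)^kf$ lies in $R[t]$ and is positive on $B\times\R$. Its degree is $2k$, and its leading coefficient $p$, the value of $f$ at $\zeta=1$, is positive. Since $1/(t-i)=(\zeta-1)/2i$, it suffices to write $P=a\bar a+\sigma b\bar b$ with $a,b\in R[i][t]$ of degree at most $k$.

Apply Lemma \ref{norm} to the product of $P/p$ and $t^2+p$, and let $Q$ be one of these two factors, of degree $2l$. Consider the map
$$(a,b)\longmapsto a-gb \bmod Q$$
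on pairs of polynomials of degree less than $l$. Its source and its target are free $R[i]$-modules of rank $2l$. It is injective at every point of $B$. Indeed, $a\equiv gb$ implies that $Q$ divides $a\bar a+\sigma b\bar b$, which is then zero for reasons of degree, so that $a=b=0$. The determinant of the map has therefore no zero on $B$, and it is a unit of $R[i]$. Taking a preimage of $-t^l$, we find $a$ monic of degree $l$ and $b$ of degree less than $l$ with $a\equiv gb$. Then $a\bar a+\sigma b\bar b$ is monic of degree $2l$ and divisible by $Q$, so it equals $Q$.

Thus $P/p=a\bar a+\sigma b\bar b$ and, putting $t=0$ in the identity for $t^2+p$, we have $p=a_0\bar a_0+\sigma b_0\bar b_0$ with $a_0,b_0\in R[i]$. The pair $(aa_0-\sigma b\bar b_0,\ ab_0+b\bar a_0)$ represents the product $P$.
\end{proof}

\begin{cor}\label{regtorus}
Every positive element of $\OO(\T^N)$ is a sum of $2N+2$ squares in $\OO(\T^N)$.
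\end{cor}

\begin{proof}
Up to the square of a unit, the function is polynomial. We conclude by induction on $N$, using Proposition \ref{step} and $\Sigma_2\cdot\Sigma_{2N}\subset\Sigma_{2N}$.
\end{proof}

\subsection{Pfister's matrices without real poles}

\begin{lem}\label{pfister}
Let $B$ be a compact real algebraic set and let $r$ be a power of $2$. Assume that every positive element of $\OO(B)$ lies in $\Sigma_{r-1}$. Then, for every positive $\sigma\in\OO(B)$, there is an $r\times r$ matrix $S$ over $\OO(B)$ such that $S^tS=\sigma I$.
\end{lem}

\begin{proof}
Choose a positive $w\in\OO(B)$ with $1<\sigma/w^2<1+1/r$. Then $\sigma/w^2=|c|^2$, where $c=(1,c')\in\OO(B)^r$ and $|c'|^2<1/r$. After applying a constant orthogonal matrix which sends $(1,0,\ldots,0)$ to $r^{-1/2}(1,\ldots,1)$, all the coordinates of $c$ are positive. Hence $\sigma$ is a sum of $r$ squares of units.

For such sums, Pfister's induction on $r$ \cite{Pf1} introduces no pole. Write $\sigma=\sigma_1+\sigma_2$, each term being a sum of $r/2$ squares of units, and let $S_1,S_2$ be the corresponding matrices. Then
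$$S=\begin{pmatrix}S_1&S_2\\-S_2^t&\sigma_2^{-1}S_2^tS_1^tS_2\end{pmatrix}$$
satisfies $S^tS=\sigma I$.
\end{proof}

\section{Positive polynomial functions on tori}\label{sec-trig}

In this section we fix $N\geq1$ and a power of two $r\geq2N+3$.

\begin{thm}\label{torus}
Every $f\in\R[\T^N]$ which is positive on $\T^N$ is a sum of $4r$ squares in $\R[\T^N]$.
\end{thm}

For $0\leq j\leq N$, let $\Lambda_j$ be the localization of $\R[\T^N]$ at the positive elements of the subring $\R[\T^j]$. We have a chain of Noetherian domains
$$\R[\T^N]=\Lambda_0\subset\Lambda_1\subset\cdots\subset\Lambda_N=\OO(\T^N),$$
and we shall move a representation of $f$ down this chain by means of orthogonal transformations.

\subsection{Splitting along a polar divisor}\label{setting}

Fix $j\geq1$ and a positive $q\in\R[\T^j]$. We scale $q$ so that $1<q<C$ on $\T^j$, for some constant $C$. Set
$$\Lambda=\Lambda_{j-1},\qquad L=\Lambda[1/q],\qquad \theta(T)=(T-1)(C-T)/C,\qquad \rho=2r.$$
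Note that $\theta(q)$ is positive on $\T^j$, whereas $\theta(0)=-1$.

\begin{lem}\label{frame}
There is a $\rho\times\rho$ matrix $M$ over $\Lambda$ such that $M^tM=\theta(q)I$.
\end{lem}

\begin{proof}
By Proposition \ref{step}, $\theta(q)=a\bar a+\sigma b\bar b$ with $a,b\in\Lambda[i]$ and a positive $\sigma\in\OO(\T^{j-1})$. By Corollary \ref{regtorus} and Lemma \ref{pfister}, there is an $r\times r$ matrix $S$ over $\Lambda$ with $S^tS=\sigma I$. Let $\mathbf a,\mathbf b$ be the matrices of multiplication by $a,b$ on $\Lambda[i]^{r/2}=\Lambda^r$. They commute, and we have $\mathbf a^t\mathbf a=a\bar aI$ and $\mathbf b^t\mathbf b=b\bar bI$. We take
$$M=\begin{pmatrix}\mathbf a&-\mathbf b^tS^t\\ S\mathbf b&\sigma^{-1}S\mathbf a^tS^t\end{pmatrix}.\qedhere$$
\end{proof}

Write $\Lambda^{2\rho}=\Lambda^\rho\oplus\Lambda^\rho$. Let $\eps_1,\ldots,\eps_\rho$ be the standard basis of the first summand, and let $v_1,\ldots,v_\rho$ be the columns of $M$, placed in the second summand. These vectors are pairwise orthogonal and $|v_k|^2=\theta(q)$.

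Let $\widehat\Lambda$ be the $q$-adic completion of $\Lambda$ and let $\widehat L=\widehat\Lambda[1/q]$. This is a topological ring in which the sets $q^l\widehat\Lambda$ form a basis of neighbourhoods of zero. The image of $L$ is dense in $\widehat L$. Since $\widehat\Lambda/q^l\widehat\Lambda=\Lambda/q^l\Lambda$, an element of $L$ whose image lies in $\widehat\Lambda$ belongs to $\Lambda$.

Choose $\nu\in\R[[T]]$ with $\nu^2\theta=-1$ and set, for $1\leq k\leq\rho$,
$$e_k=\eps_k+\nu(q)v_k,\qquad e_{-k}=\tfrac12\big(\eps_k-\nu(q)v_k\big).$$
Then $\langle e_k,e_{-k}\rangle=1$, and all the other products of these vectors are zero. So they form a hyperbolic basis of $\widehat\Lambda^{2\rho}$.

\subsection{Approximation of orthogonal transformations}

Let $\Gamma$ be the closure of the image of the orthogonal group $O_{2\rho}(L)$ in $O_{2\rho}(\widehat L)$. It is a subgroup. For $e,y\in\widehat L^{2\rho}$ with $|e|^2=\langle e,y\rangle=0$, recall the Eichler transformation
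$$E(e,y):\ \xi\longmapsto\xi+\langle\xi,y\rangle e-\langle\xi,e\rangle y-\tfrac12|y|^2\langle\xi,e\rangle e.$$
It is orthogonal, and for $\gamma\in O_{2\rho}(\widehat L)$ one has
\begin{equation}\label{eichler}
E(e,y+y')=E(e,y)E(e,y'),\qquad \gamma E(e,y)\gamma^{-1}=E(\gamma e,\gamma y).
\end{equation}

\begin{prop}\label{strong}
The group $\Gamma$ contains $E(e_k,\lambda e_l)$ for all $\lambda\in\widehat L$ and all $k,l\in\{\pm1,\ldots,\pm\rho\}$ with $k\neq\pm l$.
\end{prop}

\begin{proof}
Let $1\leq k\leq\rho$ and let $e$ be one of $e_k,e_{-k}$.

\smallskip
{\it Step 1: $E(e,\lambda\eps_l)\in\Gamma$ for $l\neq k$ and $\lambda\in\R[q,q^{-1}]$.} For a vector $u$ with $|u|^2=1$, let $s_u$ be the reflection $\xi\mapsto\xi-2\langle\xi,u\rangle u$. Take
$$u=E(e,\tfrac\lambda2\eps_l)\,\eps_l=\eps_l+\tfrac\lambda2e.$$
By \eqref{eichler} we have $s_us_{\eps_l}=E(e,\lambda\eps_l)$. It is therefore enough to approximate $u$ by vectors $u'\in L^{2\rho}$ with $|u'|^2=1$.

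We have $u=\eps_l+\alpha(q)\eps_k+\beta(q)v_k$, where $\alpha,\beta\in\R((T))$ satisfy $\alpha^2+\theta\beta^2=0$. Fix $d\geq1$. For $d'\geq d$ large enough, any Laurent polynomials $a_1,a_2,b_1$ congruent to $1,\alpha,\beta$ modulo $T^{d'}\R[[T]]$ satisfy
$$1-a_1^2-a_2^2-\theta b_1^2=T^{2d}D,\qquad D\in\R[T].$$
As $T^{d'}\R[T]$ is dense in the continuous functions on $[1,C]$, we can choose $a_1,a_2,b_1$ so small on this interval that $D$ is positive on it. By the Fej\'er--Riesz theorem, in its Markov--Luk\'acs form (see \cite[\S1.2]{Sz}), a polynomial which is non-negative on $[1,C]$ can be written $a_3^2+\theta b_2^2$ with $a_3,b_2\in\R[T]$. Write $D$ in this way, choose an index $h\notin\{k,l\}$, and set
$$u'=a_1(q)\eps_l+a_2(q)\eps_k+b_1(q)v_k+q^d\big(a_3(q)\eps_h+b_2(q)v_h\big).$$
Then $|u'|^2=1$ and $u'-u\in q^d\widehat\Lambda^{2\rho}$.

\smallskip
{\it Step 2: $E(e,\lambda\eps_l)\in\Gamma$ for $l\neq k$ and $\lambda\in\widehat L$.} We first show that $O_{\rho-1}(\Lambda)$ spans the matrix algebra $M_{\rho-1}(\Lambda)$ over $\R$. Its span is a subalgebra containing $M_{\rho-1}(\R)$, so it equals $M_{\rho-1}(\Lambda')$ for a subalgebra $\Lambda'\subset\Lambda$. The coordinates of each factor $\T$ are entries of a plane rotation, hence $\R[\T^N]\subset\Lambda'$. Let $p\in\R[\T^{j-1}]$ be positive, and scale it so that $p>1$. By Corollary \ref{regtorus}, $p=1+|w|^2$ with $w\in\Lambda^{\rho-2}$. The reflection along $(1,w)$ has the entry $1-2/p$, so $1/p\in\Lambda'$. Thus $\Lambda'=\Lambda$.

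Let $O_{\rho-1}(\Lambda)$ act on $W=\bigoplus_{l\neq k}\Lambda\eps_l$, and trivially on the orthogonal complement of $W$. It fixes $e$. By \eqref{eichler}, the set of $y\in W$ such that $E(e,\lambda y)\in\Gamma$ for all $\lambda\in\R[q,q^{-1}]$ is a real vector space stable under $O_{\rho-1}(\Lambda)$. It contains the vectors $\eps_l$, $l\neq k$, by Step 1, so it equals $W$. This proves the claim for $\lambda\in L$, and the general case follows by density.

\smallskip
{\it Step 3.} Let $e'$ be one of $e_l,e_{-l}$ with $l\neq k$, and choose $h\notin\{k,l\}$. The element $\gamma=E(e',\lambda\eps_h)$ of $\Gamma$ fixes $e$ and sends $\eps_h$ to $\eps_h+\lambda e'$. Therefore
$$E(e,\lambda e')=\gamma E(e,\eps_h)\gamma^{-1}E(e,\eps_h)^{-1}\in\Gamma.\qedhere$$
\end{proof}

\subsection{Removing the poles}

\begin{prop}\label{remove}
Let $f\in\Lambda$ and let $x\in L^{2\rho}$ be unimodular with $|x|^2=f$. There is a unimodular $x'\in\Lambda^{2\rho}$ with $|x'|^2=f$.
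\end{prop}

\begin{proof}
We may assume that $q$ is not a unit of $\Lambda$. Write the vectors of $\widehat L^{2\rho}$ as $\xi=\sum\xi_ke_k$. The transformation $E(e_k,\lambda e_l)$, which we call elementary, changes only two coordinates:
\begin{equation}\label{elem}
\xi_k\longmapsto\xi_k+\lambda\xi_{-l},\qquad \xi_l\longmapsto\xi_l-\lambda\xi_{-k}.
\end{equation}
We claim that a product $g$ of elementary transformations sends $x$ to $e_1+\frac f2e_{-1}$.

Choose a positive $p\in\R[\T^{j-1}]$ such that the matrix $M$ of Lemma \ref{frame} has its entries in $\R[\T^N][1/p]$ and $x$ is a unimodular vector over $\R[\T^N][1/pq]$. Let $D\subset\widehat L$ be generated by the image of the latter ring and by $\nu(q)$. Since $\theta(q)\nu(q)^2=-1$, the ring $D$ is a finitely generated $\R$-algebra of dimension at most $N$. The vectors $e_k$ form a basis of $D^{2\rho}$, so the coordinates $x_k$ generate the unit ideal of $D$.

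The elementary transformations with $\lambda\in\R$ generate a Zariski dense subgroup of the complex special orthogonal group $H$ of the form $\sum_{k>0}\xi_k\xi_{-k}$. The $H$-orbit of a non-zero vector $\xi\in\C^{2\rho}$ has dimension $2\rho-1$. Hence the condition $(h\xi)_1=\cdots=(h\xi)_\rho=0$ defines a subset of codimension at least $\rho-1>N$ in $H$. We apply this to the values of $x$ at the complex points of $D$. We find that, after real elementary transformations, $x_1,\ldots,x_\rho$ have no common complex zero, that is, $(x_1,\ldots,x_\rho)$ is unimodular over $D$.

By Bass's stable range theorem \cite{Bas}, a unimodular vector of length $\rho\geq\dim D+2$ over the Noetherian ring $D$ can be brought to $(1,0,\ldots,0)$ by operations $x_k\mapsto x_k+\lambda x_l$. By \eqref{elem}, these operations are induced by the $E(e_k,\lambda e_{-l})$ with $k,l>0$. We then use the $E(e_{-k},\lambda e_{-1})$ to cancel $x_{-2},\ldots,x_{-\rho}$. The last coordinate is determined by $|x|^2=f$, and the claim is proved.

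By Proposition \ref{strong} we have $g\in\Gamma$. So there is $\gamma\in O_{2\rho}(L)$ such that $x'=\gamma x$ satisfies
$$x'\equiv e_1+\tfrac f2e_{-1}\pmod{q\widehat\Lambda^{2\rho}}.$$
Then $|x'|^2=f$ and $x'\in\Lambda^{2\rho}$. The ideal of $\Lambda$ generated by the coordinates of $x'$ contains a power of $q$, because $x'$ is unimodular over $L$. It is the unit ideal modulo $q$, because $\langle x',e_{-1}\rangle\equiv1$. Hence it is the unit ideal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
By Corollary \ref{regtorus}, $f=|x|^2$ with $x\in\Lambda_N^{4r}$. This vector is unimodular since $f$ is a unit of $\Lambda_N$. A unimodular vector over $\Lambda_j$ is a unimodular vector over $\Lambda_{j-1}[1/q]$ for some positive $q\in\R[\T^j]$. So we can apply Proposition \ref{remove} successively for $j=N,\ldots,1$.
\end{proof}

\section{A uniform denominator on compact varieties}\label{sec-unif}

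Let $n\geq1$. For a finitely generated $\R$-algebra $A$, we denote by $V=\Hom_\R(A,\C)$ its set of complex points and by $X=\Hom_\R(A,\R)$ its set of real points.

\subsection{Reduction of the embedding dimension}

\begin{defn}
We say that $A$ is \emph{$n$-admissible} if $\dim A\leq n$ and $A$ has generators $x_1,\ldots,x_{2n+2}$ such that the closure $\overline V$ of $V$ in $\PP^{2n+2}(\C)$ has no real point at infinity. In that case $X$ is compact.
\end{defn}

\begin{lem}\label{project}
Assume that $\dim A\leq n$ and that $X$ is compact. Every $f\in A$ lies in an $n$-admissible subalgebra all of whose real points are restrictions of points of $X$.
\end{lem}

\begin{proof}
Take generators $y_1=f,y_2,\ldots$ of $A$. For a large constant $C$, the element $C-\sum y_k^2$ is a sum of squares in $A$ by Schm\"udgen's theorem \cite{Sc}. After adding generators we may therefore assume that $\sum y_k^2=C$. The points at infinity of $\overline V$ then satisfy $\sum y_k^2=0$, so they are not real.

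Let $\pi=(x_1,\ldots,x_{2n+1})$ be a tuple of real linear forms in the $y_k$. For a fixed $y\in V\setminus X$, the condition $\pi(\im y)=0$ has codimension $2n+1$ in the space of all such tuples. For a fixed point at infinity $(0:y)$, the vectors $\re y$ and $\im y$ are independent, and the condition that their images under $\pi$ be dependent has codimension $2n$. The semialgebraic sets $V\setminus X$ and $\overline V\setminus V$ have dimension at most $2n$ and $2n-2$ respectively. So we can choose $\pi$ such that neither condition holds at any point.

Put $x_{2n+2}=f$. The linear projection to $\PP^{2n+2}(\C)$ given by $x_1,\ldots,x_{2n+2}$ is defined on the whole of $\overline V$, and it sends non-real points to non-real points. The image of $\overline V$ is Zariski closed and its affine part is the image of $V$. This affine part is thus the set of complex points of the subalgebra generated by $x_1,\ldots,x_{2n+2}$, which has the required properties.
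\end{proof}

\subsection{Mapping to a torus}

From now on, $r$ is the least power of two such that $r\geq8n+5$. It is a multiple of $16$ smaller than $16n+10$, so that $r\leq16n$.

\begin{prop}\label{uniform}
Let $A$ be $n$-admissible. There is $s\in\Sigma_{18n+8}(A)$ such that, for every $g\in A$ which is positive on $X$,
$$(1+s)^{2k}g\in\Sigma_{64n}(A)\quad\text{for all large }k.$$
Moreover, such an element $g$ is a sum of $8n+4$ squares in $\OO(X)$.
\end{prop}

\begin{proof}
Set $m=2n+2$, $N=4n+1$ and $Q=x_0^2+\cdots+x_m^2$. We choose $N$ pairs of real forms $(\phi_j,\psi_j)$ in $x_0,\ldots,x_m$. For $j\leq m$, let $(\phi_j,\psi_j)=(x_j,x_0)$. For the $2n-1$ remaining indices, $\phi_j$ is a quartic form and $\psi_j=Q^2+\kappa_j^2$, where $\kappa_j$ is a quadratic form. For a fixed non-real point $y$, the equation
\begin{equation}\label{real}
\im\big(\phi_j(y)\overline{\psi_j(y)}\big)=0
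\end{equation}
is a non-trivial polynomial condition on $(\phi_j,\kappa_j)$. Indeed, we can make $\psi_j(y)\neq0$, and real quartic forms take all complex values at a representative of $y$. The points at infinity of $\overline V$ are not real and form a set of dimension at most $2n-2$. So we can choose the forms in such a way that none of these points satisfies \eqref{real} for all $j>m$.

We now put $x_0=1$ and $q=\prod_j(\psi_j^2+\phi_j^2)\in A$. The $j$-th factor can be written $a_j^2+b_j$, with $a_j=1$ or $a_j=Q^2$, and $b_j\in\Sigma_3$. We have
$$q=\prod_ja_j^2+\sum_jb_j\prod_{l<j}(\psi_l^2+\phi_l^2)\prod_{l>j}a_l^2 .$$
Each term of the sum lies in $\Sigma_4$, and the first product is an even power of $1+x_1^2+\cdots+x_m^2$. By \eqref{bernoulli}, $q=1+s$ where $s$ is a sum of $4N+m+2=18n+8$ squares.

Define $\Phi:\R[\T^N]\to A[1/q]$ by $\zeta_j\mapsto(\psi_j+i\phi_j)/(\psi_j-i\phi_j)$, and let $J$ be its kernel. We claim that every zero $\zeta\in\T^N$ of $J$ is the image of a point of $X$. The complex zero set of $J$ is the Zariski closure of the image of $V\setminus\{q=0\}$. This image is constructible, so its Zariski closure and its Euclidean closure coincide. By compactness of $\overline V$, there is then $y\in\overline V$ such that
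$$\psi_j(y)+i\phi_j(y)=\zeta_j\big(\psi_j(y)-i\phi_j(y)\big)\quad\text{for all }j.$$
Comparing absolute values gives \eqref{real} for all $j$. The indices $j>m$ show that $y$ is not at infinity, and the indices $j\leq m$ then show that $y$ is real. As $q(y)>0$, the claim follows.

Let $g\in A$ be positive on $X$. The image of $\Phi$ contains $1/(1+x_j^2)$ and $x_j/(1+x_j^2)$ for $j\leq m$. So, for a suitable power $w$ of $\prod_{j\leq m}(1+x_j^2)$, we have $g=w^2\Phi(G)$ with $G\in\R[\T^N]$. By the claim, $G$ is positive on the zero set of $J$ in $\T^N$. Adding to $G$ a large multiple of the sum of the squares of generators of $J$, we may assume that $G$ is positive on $\T^N$. By Theorem \ref{torus}, $g$ is a sum of $4r\leq64n$ squares in $A[1/q]$, which is the first assertion. The second one follows in the same way from Corollary \ref{regtorus}.
\end{proof}

\begin{cor}\label{regcompact}
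Let $B$ be a compact real algebraic set of dimension at most $n$. For every positive $\sigma\in\OO(B)$, there is an $r\times r$ matrix $S$ over $\OO(B)$ such that $S^tS=\sigma I$.
\end{cor}

\begin{proof}
A regular function is polynomial up to the square of a unit. By Lemma \ref{project} and Proposition \ref{uniform}, every positive element of $\OO(B)$ is thus a sum of $8n+4\leq r-1$ squares. We apply Lemma \ref{pfister}.
\end{proof}

\section{Positivstellens\"atze without denominator}\label{sec-pss}

\subsection{In rings of polynomial functions}

We need a standard consequence of the Stone--Weierstrass theorem.

\begin{lem}\label{sw}
Let $Y\subset\R^d$ be compact and let $F,H$ be polynomials such that $F>0$ on $Y\cap\{H\geq0\}$. There is a polynomial $p$ such that $F-p^2H>0$ on $Y$.
\end{lem}

\begin{proof}
The continuous function $p=c\max(-H,0)$ has this property for a large constant $c$, and so has any polynomial close enough to it on $Y$.
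\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $A$ be a finitely generated $\R$-algebra of dimension at most $n$, where $n\geq1$, and assume that $X=\Hom_\R(A,\R)$ is compact (possibly empty). Then every $f\in A$ which is positive on $X$ is a sum of $228n+21\leq250n$ squares in $A$.
\end{thm}

\begin{proof}
By Lemma \ref{project} we may assume that $A$ is $n$-admissible. Put $\ell=64n$ and $\ell'=18n+8$. Let $s\in\Sigma_{\ell'}$ be given by Proposition \ref{uniform}, and let $q=1+s$. After scaling $f$, we can choose $C>0$ such that $f>2$, $f^2<C$ and $s<C$ on $X$. Then there is $k$ such that the three elements
$$q^{2k}(f-2),\qquad q^{2k}(C-f^2),\qquad q^{2k}(s+\tfrac12)(C-s)$$
lie in $\Sigma_\ell$. The last one is $H(s)$, where $H=(1+T)^{2k}(T+\frac12)(C-T)$.

We first show that
\begin{equation}\label{onevar}
\tau\in\R[T],\quad \tau>0\text{ on }[0,C]\quad\Longrightarrow\quad\tau(s)\in\Sigma_{\ell+\ell'+2}.
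\end{equation}
The set $\{H\geq0\}=\{-1\}\cup[-\frac12,C]$ is compact. By Lemma \ref{sw}, there is $p_0\in\R[T]$ such that $F=\tau-p_0^2T$ is positive on it. Choose $a>0$ such that $H\leq-1$ for $|T|\geq a$. By Lemma \ref{sw} again, there is $p_1$ such that $F-p_1^2H>0$ on $[-3a,3a]$. Let $p_2=(T/2a)^d$. For large $d$, the polynomial $F-(p_1^2+p_2^2)H$ is positive on $\R$. Indeed, $p_2$ is small on $[-a,a]$, we have $-H\geq1$ outside this interval, and $p_2^2>|F|$ for $|T|\geq3a$. This polynomial is therefore a sum of two squares, and we get
$$\tau(s)\in\Sigma_2+p_0(s)^2s+\big(p_1(s)^2+p_2(s)^2\big)H(s).$$
Since $\ell$ is even, \eqref{onevar} follows.

Now let $p\in\R[T]$ approximate $(1+T)^{-k}$ on $[0,C]$, and set
$$\delta=1-(1+T)^{2k}p^2,\qquad \tau=\tfrac32-2\delta-\tfrac12C\delta^2(1+T)^{2k}.$$
If the approximation is good enough, $\tau$ is positive on $[0,C]$. With $p,\delta,\tau$ evaluated at $s$, the following identity holds in $A$:
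$$f=p^2q^{2k}(f-2)+\tfrac12(1+\delta f)^2+\tfrac12\delta^2q^{2k}(C-f^2)+\tfrac12\delta^2f^2(q^{2k}-1)+\tau .$$
Indeed, the first term is $(1-\delta)(f-2)$, and the four others add up to $2-2\delta+\delta f$. By \eqref{bernoulli} and \eqref{onevar}, the five terms are sums of $\ell$, $1$, $\ell$, $\ell'+2$ and $\ell+\ell'+2$ squares respectively. The total is $3\ell+2\ell'+5=228n+21$.
\end{proof}

\begin{rem}
\begin{enumerate}
\item When $X$ is empty, the theorem says that $-1$ is a sum of $250n$ squares in $A$. In the algebra $\R[x_0,\ldots,x_n]/(1+x_0^2+\cdots+x_n^2)$, which has dimension $n$, the element $-1$ is not a sum of $n$ squares \cite{DLP}. So the bound cannot be made sublinear.
\item Compactness is needed, even for positive elements which are already sums of squares. For every $m$ there is a sum of squares $f\in\R[x,y]$ which is not in $\Sigma_m$ \cite{CDLR}. The elements of $\Sigma_m$ of bounded degree form a closed set, so $f+c\notin\Sigma_m$ for small $c>0$.
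\item The proof gives no bound on the degrees of the squares.
\end{enumerate}
\end{rem}

\subsection{The theorems of Reznick and Putinar}

\begin{cor}\label{reznick}
Let $f\in\R[x_0,\ldots,x_n]$ be a positive definite form of degree $2d$. For every large $k$, the form $(x_0^2+\cdots+x_n^2)^{2k-d}f$ is a sum of $250n$ squares of forms.
\end{cor}

\begin{proof}
Let $Q=x_0^2+\cdots+x_n^2$ and let $A$ be the algebra generated by the fractions $x_jx_l/Q$. It has dimension $n$, and its set of real points is $\PP^n(\R)$. For every large $k$, a given element of $A$ can be written $P/Q^k$ with $P$ a form of degree $2k$. We apply Theorem \ref{main} to $f/Q^d$.
\end{proof}

\begin{cor}\label{putinar}
Let $f,g_1,\ldots,g_l\in\R[x_1,\ldots,x_n]$, and assume that $f$ is positive on the set $\{|x|^2\leq1,\ g_1\geq0,\ldots,g_l\geq0\}$. Then
$$f=\sigma_0+(1-|x|^2)\,\sigma_1+p_1^2g_1+\cdots+p_l^2g_l,$$
where the $p_j$ are polynomials and $\sigma_0,\sigma_1$ are sums of $250n$ squares of polynomials.
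\end{cor}

\begin{proof}
Applying Lemma \ref{sw} $l$ times, we find $p_1,\ldots,p_l$ such that $F=f-\sum p_j^2g_j$ is positive on the unit ball. By Theorem \ref{main}, $F=\sum_{j=1}^{250n}(a_j+yb_j)^2$ in $\R[x,y]/(y^2+|x|^2-1)$, with $a_j,b_j\in\R[x]$. We take the part of this identity which is even in $y$.
\end{proof}

\subsection{In the ring $\SR^0(\R^n)$}

Recall from \cite{FMQ} that $\SR^0(\R^n)$ is the ring of continuous functions on $\R^n$ which are regular on a non-empty Zariski open subset. Here neither compactness nor strict positivity is required.

\begin{thm}\label{regulous}
Every non-negative $f\in\SR^0(\R^n)$ is a sum of $16n$ squares in $\SR^0(\R^n)$. If $f$ is a regular function, for instance a polynomial, it is a sum of $16n$ squares of locally Lipschitz regulous functions.
\end{thm}

\begin{proof}
We may assume $f\neq0$. By \cite[Thm. 6.1]{FMQ}, $f=|g|^2$ for some $e$ and some $g\in\SR^0(\R^n)^e$. If $f$ is regular, $g$ can be chosen locally Lipschitz by \cite{Ba}.

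The points $[g(x)]$ with $g(x)\neq0$ form a semialgebraic subset of $\PP^{e-1}(\R)$ of dimension at most $n$. Its Zariski closure $B$ is a compact affine real algebraic variety of dimension at most $n$. Since $r\geq n+1$, there is a linear map $\pi:\R^e\to\R^r$ such that $\pi(y)\neq0$ for all $[y]\in B$. The function $\sigma=|y|^2/|\pi(y)|^2$ is regular and positive on $B$. Let $S$ be the matrix given by Corollary \ref{regcompact}, and extend its entries to regular functions on $\PP^{e-1}(\R)$. Define
$$v:\R^e\to\R^r,\qquad v(y)=S([y])\,\pi(y),\qquad v(0)=0.$$
This map is regular outside the origin and homogeneous of degree one, hence Lipschitz. Moreover $|v(y)|^2=|y|^2$ when $[y]\in B$. So $f=|v\circ g|^2$, and the $r\leq16n$ components of $v\circ g$ are regulous. They are locally Lipschitz whenever $g$ is.
\end{proof}

\end{document}
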